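\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\wt}{\operatorname{wt}}

\title{Transition probabilities for the open TASEP\\ and the open KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The invariant measures of KPZ-class models on an interval with two open boundaries are known explicitly, while their time-dependent laws have remained unknown. We compute the transition probabilities of the totally asymmetric simple exclusion process on a finite segment, for every initial condition and all entry and exit rates. The answer is one contour integral of the square root of a determinant. We then take the limit on the relaxation scale $t\sim L^{3/2}$. This gives a Fredholm determinant formula for the transition probabilities of the open KPZ fixed point, for all real boundary parameters and all upper semicontinuous initial data. The main idea is an intertwining between the Markov generator and a free-fermion spin chain with one extra spin at each boundary.
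\end{abstract}

\tableofcontents

\section{Introduction}

Let $L\ge1$ be an integer and let $\alpha,\beta>0$. In the \emph{open TASEP}, particles enter site $1$ at rate $\alpha$, jump one step to the right at rate $1$, and leave site $L$ at rate $\beta$. Each site holds at most one particle. We work with the height function, which also records the current. It takes values in
\[
\Omega_L=\{h\colon\{0,\dots,L\}\to\mathbb Z\ :\ h(0)\in2\mathbb Z,\ |h(k)-h(k-1)|=1\text{ for }1\le k\le L\},
\]
and site $k$ is occupied when $h(k)-h(k-1)=1$. Call $k\in\{0,\dots,L\}$ a \emph{peak} of $h$ if $h$ is lower at each neighbor of $k$. At a peak, $h$ \emph{flips} to $h^k=h-2\cdot\mathbf 1_{\{k\}}$ at rate $r_k$, where $r_0=\alpha$, $r_L=\beta$, and $r_k=1$ otherwise. We write $\PP_f$ for the law of the process $(h_t)$ with $h_0=f$.

The stationary theory of this model and its relatives is well developed. The invariant measure of open TASEP was found in \cite{DEHP}. For the open KPZ equation with Neumann parameters $\uu,\vv$, it was described in \cite{CK,BKWW,BLD,BCY}. Dunlap, Gu and Rosati \cite{DGR} verified the formula for all real $\uu,\vv$ by stochastic analysis; see also \cite{SY}. On long intervals these measures have a common scaling limit \cite{BLD,BWW,BZ}. That limit is expected to be invariant for a universal Markov process on $[0,1]$, the \emph{open KPZ fixed point}, which should govern the evolution on times of order $L^{3/2}$.

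Much less is known about the evolution itself. The time-dependent law of TASEP and its scaling limit have been computed on the line \cite{Sch,MQR}, on the ring \cite{Pro,BL,BLL}, and on the half-line \cite{Zha,GMRW}. On the interval there is detailed information about the spectrum of the generator, but we know of no corresponding formula for the law at a finite time. The purpose of this paper is to provide one.

To state it, put $u=\alpha-\frac12$ and $v=\beta-\frac12$, and define the following rational functions of a complex variable $\zeta$:
\begin{equation}\label{eq:basic}
a=\tfrac12-\zeta,\quad b=\tfrac12+\zeta,\quad J_u=\frac{2\zeta}{\zeta^2-u^2},\quad \Phi=\frac{J_uJ_v}{(ab)^L},\quad m(x,y)=a^{\frac{x+y}2}b^{\frac{x-y}2}.
\end{equation}
For $q\ne0$, the \emph{Bethe roots} are the $2L+4$ zeros of
\[
\mathcal P(\zeta)=(ab)^L(\zeta^2-u^2)(\zeta^2-v^2)-4q\zeta^2 .
\]
For generic $(\alpha,\beta,q)$ they are distinct. In that case they avoid $0,\pm\frac12,\pm u,\pm v$ and solve $q\Phi=1$. To $f\in\Omega_L$ we attach the functions
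\[
\Xi^f_0=\frac{a\,m(0,f(0))}{\zeta-u},\qquad
\Xi^f_{L+1}=\frac{aJ_u\,m(-L,f(L))}{\zeta-v},
\]
and, for $1\le k\le L$,
\[
\Xi^f_k=\begin{cases}m(k,f(k)),&f(k)>f(k-1);\\ J_u\,m(1-k,f(k-1)),&f(k)<f(k-1).\end{cases}
\]
For $f,g\in\Omega_L$ and $t\ge0$, when the roots are distinct, set
\begin{equation}\label{eq:D}
D_t(f,g;q)=q\,e^{-t(\frac L2+u+v)}\alpha^{f(0)+g(0)}\Big(\frac{\beta^2}{q}\Big)^{\frac{f(L)+g(L)}2}
\det\bigg[\sum_{\mathcal P(\zeta)=0}\frac{e^{t\zeta}\,\Phi}{a^2J_u\Phi'}\,\Xi^g_i\,\Xi^f_j\bigg]_{i,j=0}^{L+1}.
\end{equation}

\begin{thm}\label{thm:finite}
The function $D_t(f,g;q)$ extends holomorphically to $(\alpha,\beta,q)\in(\mathbb C\setminus\{0\})^3$, where it is the square of a holomorphic function. For all $\alpha,\beta>0$, all $f,g\in\Omega_L$ and all $t\ge0$,
\[
\PP_f\big(h_t(k)+g(k)\le0\text{ for }0\le k\le L\big)=\bigg|\oint\sqrt{D_t(f,g;q)}\,\frac{\dif q}{2\pi\ii q}\bigg|.
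\]
The integral is over any circle centered at $0$, and either holomorphic square root may be used.
\end{thm}

These probabilities determine the whole law of $h_t$ by inclusion--exclusion. The modulus only removes a constant factor in $\{\pm1,\pm\ii\}$.

For the scaling limit, let $\mathrm{UC}$ be the set of upper semicontinuous functions $[0,1]\to[-\infty,\infty)$ that are not identically $-\infty$. We say that $\ff_n\to\ff$ in $\mathrm{UC}$ if $\max(\ff_n+\psi)\to\max(\ff+\psi)$ for every continuous $\psi$. This is convergence of hypographs. It is metrizable, and the sets $\{|\max\ff|\le C\}$ are compact. Write $\eps=L^{-1/2}$, and for $f\in\Omega_L$ put $\hat f(x)=\eps f(Lx)$, interpolating linearly. Every element of $\mathrm{UC}$ is a limit of such functions. Given $\uu,\vv\in\mathbb R$ and $T>0$, we consider the regime
\begin{equation}\label{eq:scaling}
L\to\infty\text{ with }L\text{ even},\quad \alpha=\frac{1+\eps\uu}2,\quad\beta=\frac{1+\eps\vv}2,\quad t\in4\mathbb N,\quad \eps^3t\to T.
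\end{equation}

\begin{thm}\label{thm:limit}
Let $\uu,\vv\in\mathbb R$ and $T>0$, and fix $\kappa\ge10$ with $\kappa>2\max\{|\uu|,|\vv|\}$. Suppose that $f_L,g_L\in\Omega_L$ satisfy $\hat f_L\to\ff$ and $\hat g_L\to\sg$ in $\mathrm{UC}$. Then, in the regime \eqref{eq:scaling},
\[
\PP_{f_L}\big(h_t+\tfrac t2+g_L\le0\big)\longrightarrow F_T(\ff,\sg):=\bigg|\oint\sqrt{\mathsf D(\zz)}\,\frac{\dif\zz}{2\pi\ii\zz}\bigg|,
\]
where the circle is centered at $0$ and has radius less than $e^{-\kappa^2}/4$. The function $\mathsf D=\mathsf D_0$ is defined in \eqref{eq:Dfred}. It is an explicit prefactor times a Fredholm determinant on the roots of
\[
e^{-p^2}(p^2-\uu^2)(p^2-\vv^2)=\zz p^2 .
\]
It extends holomorphically to the parameter values at which roots coincide, and it has a holomorphic square root.
\end{thm}

Taking $\sg$ finite at finitely many points gives the multipoint distributions. Flat and narrow wedge initial data are both included.

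\begin{cor}\label{cor:markov}
For all $\uu,\vv\in\mathbb R$ there is a Markov process $(\mathsf h_T)$ on $\mathrm{UC}$ whose transition probabilities are determined by
\[
\PP\big(\mathsf h_T+\sg\le0\mid\mathsf h_0=\ff\big)=F_T(\ff,\sg),\qquad \ff,\sg\in\mathrm{UC}.
\]
If $\hat h_0\to\ff$, then $\hat h_t+\eps t/2$ converges in law to $\mathsf h_T$ in the regime \eqref{eq:scaling}, jointly for finitely many times.
\end{cor}

We take this process as the definition of the open KPZ fixed point. Our results concern TASEP and its limit. We do not treat the open KPZ equation itself at finite times. Theorem~\ref{thm:limit} also leaves out the case $\uu=\vv=+\infty$, which corresponds to fixed $\alpha,\beta>\frac12$.

\subsection{Our method}

The generator of open TASEP is the sum of a hopping term and a diagonal loss term. In fermionic variables the hopping term is quadratic, but the loss term is quartic. We keep the hopping term and replace the loss term by a magnetic field, obtaining a free-fermion operator $H_h$. The field is aligned with a reference configuration $h$. The boundary rates enter through the fields on two extra spins, which record the parities of the numbers of entries and exits.

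The key observation is that flipping a peak of $h$ conjugates $H_h$ by a very simple operator. Composing these conjugations produces vectors $\Psi_h$ on which one fixed free-fermion operator acts exactly as the Markov generator does.

\subsubsection{A toy example}

Let $L=1$, start from the empty site, and label the height functions by the number $n$ of flips. The operator acts by $H|n\rangle=|n+1\rangle+c_n|n\rangle$, where
\[
(c_0,c_1,c_2,c_3)=(0,-\alpha,1-\alpha-\beta,-\beta).
\]
This is not a Markov generator. Our construction expresses the probability of at least two flips by time $t$ as $\alpha\beta(\langle2|-(1-\alpha)\langle3|)e^{tH}|0\rangle$. The Laplace transform of this expression is
\[
\frac{\alpha\beta}{s(s+\alpha)(s+\alpha+\beta-1)}\Big(1-\frac{1-\alpha}{s+\beta}\Big)=\frac{\alpha\beta}{s(s+\alpha)(s+\beta)}.
\]
The spurious pole cancels, and the answer is correct.

\subsubsection{Key steps in the proof}

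The intertwining writes the probability as the constant term of a free-fermion matrix element. The square of such a matrix element is a determinant, and diagonalizing the one-particle operator turns it into \eqref{eq:D}.

To take the limit, we view the functions $\Xi^f_k$ as boundary values of a harmonic function for a random walk. The walk crosses the interval back and forth, jumps upward at each end, and is killed on touching $f$. Its loops evaluate the dominant $L\times L$ minor exactly, and its hitting distribution describes what is left. The data $f$ and $g$ then enter only through maxima of the form $\max(\hat f-\omega)$, with $\omega$ a random walk. This is why arbitrary upper semicontinuous data cause no difficulty. Since every estimate holds for complex $\uu,\vv$, there is no need to distinguish between phases.

\subsection{Related work}

A Bethe ansatz for the spectrum of the open exclusion process was given by de Gier and Essler \cite{GE}. The function $\Phi$ appears, in another variable, in the formula of Lazarescu and Mallick \cite{LM} for the large-time cumulants of the current. Bethe equations of the form $q\Phi=1$ are due to Cramp\'e and Nepomechie \cite{CN}. Godreau and Prolhac \cite{GP} used them to study the spectral gaps. We do not use these results, but our roots are of the same form.

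On the ring, a contour integral of a Fredholm determinant over Bethe roots was found by Prolhac \cite{Pro} and by Baik and Liu \cite{BL}. The idea of encoding initial data by random walk hitting times is due to Matetski, Quastel and Remenik \cite{MQR}. It was carried over to the ring by Baik, Liao and Liu \cite{BLL}, whose result is the closest analogue of Theorem~\ref{thm:limit}. Pfaffian formulas for TASEP with one boundary are in \cite{Zha,GMRW}. The half-space and periodic directed landscapes were constructed in \cite{DZ} and \cite{ACS}.

The conjugations in Lemma~\ref{lem:conj} are of the kind that generate birational Weyl group actions \cite{NY}, here in a spin representation of affine type $D$. The known link between TASEP on the ring and the $K$-theory of Grassmannians \cite{MS} suggested looking at the orthogonal case. Neither theory is needed in the proofs.

\subsection{Outline of the paper}

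Section~\ref{sec:objects} defines the Fredholm determinant, both before and after the limit. Section~\ref{sec:main} derives the main results from four propositions. These are proved in Sections~\ref{sec:fermion}, \ref{sec:reduction} and~\ref{sec:asym} and in Appendix~\ref{sec:tight}.

\subsection{Notation}

We put $w=a/b$, so that $\zeta=\frac{1-w}{2(1+w)}$ and $ab=\frac w{(1+w)^2}$. The coefficient of $w^k$ in a Laurent series $\Theta$ is $[\Theta]_k$. In identities, $\pm$ is a sign that may depend on $L,t,f,g$ and on matrix indices, but not on $\alpha,\beta,q$ or $\zeta$. We write $\{A,B\}=AB+BA$.

\section{Roots, killed walks, and the Fredholm determinant}\label{sec:objects}

Fix $\kappa\ge10$, and let $\mathcal O$ be the set of $(\uu,\vv,\zz)\in\mathbb C^3$ with $|\uu|,|\vv|<\kappa/2$ and $0<|\zz|<e^{-\kappa^2}/4$. In this section either $\eps=0$, or $\eps=L^{-1/2}$ with $L$ even and large in terms of $\kappa$. In the second case $t\in4\mathbb N$, and $\ff=\hat f$, $\sg=\hat g$ with $f,g\in\Omega_L$. We use the following dictionary.
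\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
&\eps>0&\eps=0\\\hline
\omega(s),\ 0\le s\le1&\eps\times(\text{simple random walk at time }Ls)&\text{standard Brownian motion}\\
\int\cdots\dif y&2\eps\sum_{y\in2\eps\mathbb Z}&\int_{\mathbb R}\cdots\dif y\\
\ee_p(y)&\big(\frac{1+\eps p}{1-\eps p}\big)^{y/2\eps}&e^{py}\\
\mu(p)=\E\,\ee_p(\omega(1))&(1-\eps^2p^2)^{-L/2}&e^{p^2/2}\\
\mathcal E(p)&e^{t\eps p/2}\big(\frac{1-\eps p}{1+\eps p}\big)^{t/4}&e^{-Tp^3/6}
\end{array}
\]
Define $\varrho(p)$ by $|\ee_p(y)|=e^{\varrho(p)y}$, so that $\varrho=\operatorname{Re}p$ when $\eps=0$. Let $\mathcal L\phi(p)=\int\phi(y)\ee_{-p}(y)\,\dif y$. Put
\[
j_\uu(p)=\frac p{p^2-\uu^2},\qquad \varphi=j_\uu j_\vv\mu^2,\qquad \ell=\frac{\varphi'}\varphi .
\]
For $\eps>0$, the link with \eqref{eq:basic} is
\begin{equation}\label{eq:change}
\zeta=\frac{\eps p}2,\quad u=\frac{\eps\uu}2,\quad v=\frac{\eps\vv}2,\quad \zz=\frac{4^{L+2}q}{\eps^2},\qquad\text{so that}\qquad J_u=\frac4\eps j_\uu,\quad q\Phi=\zz\varphi .
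\end{equation}

\subsection{The roots}

Let $R$ be the set of zeros of $\mu(p)^{-2}(p^2-\uu^2)(p^2-\vv^2)-\zz p^2$.

\begin{lem}\label{lem:roots}
We have $R=R_+\sqcup R_0\sqcup R_-$, where $\varrho>\kappa$ on $R_+$, $R_-=-R_+$, and $R_0$ consists of four roots, counted with multiplicity, in the disc $|p|<2\kappa/3$. On $R_\pm$ we have $|\ell(p)|\ge|p|$, so these roots are simple. If $\eps>0$ then $|R_+|=L$. Moreover $|\zz\varphi|\le\frac14$ on the curve $\varrho=\kappa$.
\end{lem}

\begin{proof}
The disc lies in $\{|\varrho|\le3\kappa/4\}$. Outside it, $|j_\uu|,|j_\vv|\le1$. Where $|\varrho|\le\kappa$ we have $|\mu|\le e^{\kappa^2/2}$. So $|\zz\varphi|\le\frac14$ on the part of $\{|\varrho|\le\kappa\}$ outside the disc, and Rouch\'e's theorem gives the counts. On $R_\pm$ we have $|\mu|^{-2}=|\zz j_\uu j_\vv|\le1$, and hence $|1-\eps^2p^2|\le1$. Therefore
\[
|\ell(p)|=\Big|\frac{2p}{1-\eps^2p^2}+\frac{j_\uu'}{j_\uu}+\frac{j_\vv'}{j_\vv}\Big|\ge2|p|-\frac8{|p|}\ge|p|.\qedhere
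\]
\end{proof}

For the rest of the section we assume that the four roots in $R_0$ are distinct. They then avoid $0,\pm\uu,\pm\vv$.

\subsection{Killed walks}

Let $M^+=\max_s(\ff(1-s)-\omega(s))$ and $M^-=\max_s(\ff(s)-\omega(s))$. Define
\[
P^\pm\phi(y)=\E[\phi(y+\omega(1));\,y>M^\pm],\qquad Q^\pm\phi(y)=\E[\phi(y+\omega(1));\,y\le M^\pm].
\]
Thus $P^+$ carries a density from $x=0$ to $x=1$ along paths that stay above $\ff$, and $P^-$ carries it back. The operators $Q^\pm$ collect the remaining paths. The upward jumps at the ends have the kernel
\[
k_\uu(y)=\frac{\ee_\uu(y)+\ee_{-\uu}(y)}{2(1-\eps^2\uu^2)}\big(\mathbf 1_{y>0}+\tfrac12\mathbf 1_{y=0}\big).
\]
It satisfies $\mathcal Lk_\uu=j_\uu$ on $\{\varrho\ge\kappa\}$, as well as
\begin{equation}\label{eq:kbound}
|k_\uu(y)|\le2e^{3\kappa y/4}\qquad\text{and}\qquad\int_{y\ge0}2e^{-\kappa y/4}\,\dif y\le1 .
\end{equation}
On pairs $\phi=(\phi_+,\phi_-)$ put
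\[
\mathbf P\phi=(P^+\phi_+,P^-\phi_-),\quad \mathbf Q\phi=(Q^+\phi_+,Q^-\phi_-),\quad \mathbf J\phi=(k_\uu*\phi_-,\ \zz\,k_\vv*\phi_+).
\]

The index set of the determinant is $R_+\sqcup\{\mathrm l,\mathrm r\}$. To each index $i$ we attach a number $\xi_i$, a weight $\theta_i$, and two pairs $\nu_i,\tilde\nu_i$:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
i&\xi_i&\theta_i&\nu_i&\tilde\nu_i\\\hline
\mathrm l&\uu&1&(\ee_\uu,0)&\mathbf P\nu_i\\
\mathrm r&\vv&1&(0,\ee_\vv)&\mathbf P\nu_i\\
\xi\in R_+&\xi&j_\uu(\xi)(1+\eps\xi)^{-2}\ell(\xi)^{-1}&(\ee_\xi,\ \zz j_\vv(\xi)\mu(\xi)\ee_\xi)&-\mathbf Q\nu_i
\end{array}
\]
Now set
\begin{equation}\label{eq:phi}
\phi_i=\nu_i+\sum_{n\ge0}(\mathbf J\mathbf P)^n\mathbf J\tilde\nu_i,\qquad
\mathcal X\phi=\mu^{-1}\mathcal L[Q^+\phi_+]+j_\uu\,\mathcal L[Q^-\phi_-],
\end{equation}
and $X^\ff_i(p)=\mathcal X\phi_i(p)$ for $p\in R_0\cup R_-$. The terms $\mathcal L[Q^\pm\ee_\xi]$ with $\xi\in\{\uu,\vv\}$ are understood by meromorphic continuation in $p$, through the formula
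\begin{equation}\label{eq:cont}
\mathcal L[Q^\pm\ee_\xi](p)=\E\big[\ee_\xi(\omega(1)+M^\pm)\,\ee_{-p}(M^\pm)\big]\,\frac{(1+\eps\xi)(1-\eps p)}{\xi-p}.
\end{equation}

\subsection{Loops and the determinant}

Let $\omega_1,\omega_2,\dots$ be independent copies of $\omega$. Given $y_1,\dots,y_{2n-1}$, put $Y_l=\sum_{i<l}(\omega_i(1)+y_i)$, and define $y_{2n}$ by the closing condition $Y_{2n+1}=0$. Let $\ff_l(s)=\ff(s)$ for odd $l$ and $\ff_l(s)=\ff(1-s)$ for even $l$, and similarly for $\sg$. With maxima taken over $1\le l\le2n$ and $0\le s\le1$, define
\begin{equation}\label{eq:M}
\mathcal M=\sum_{n\ge1}\frac{\zz^n}n\,\E\int\big[\max(\ff_l-Y_l-\omega_l)+\max(\sg_l+Y_l+\omega_l)\big]\prod_{l=1}^nk_\vv(y_{2l-1})k_\uu(y_{2l})\prod_{l=1}^{2n-1}\dif y_l .
\end{equation}
For $\eps=0$ let
\[
\mathcal T=-\frac T{4\pi}\int_{\mathbb R}p^2\log(1-\zz\varphi(p))\,\dif s,\qquad p=\kappa+\ii s.
\]
For $\eps>0$ use the same formula with $\eps^3t$ in place of $T$, with $p=\eps^{-1}\tanh(\eps(\kappa+\ii s))$, and with $|s|\le\pi/2\eps$. Finally, put
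\[
K(i,j)=\frac{\theta_i}{\mathcal E(\xi_i)}\sum_{p\in R_0\cup R_-}\frac{\mathcal E(p)\,X^\sg_i(p)\,X^\ff_j(p)}{(1-\eps p)^2j_\uu(p)\ell(p)}
\]
and
\begin{equation}\label{eq:Dfred}
\mathsf D_\eps(\zz)=\frac\zz4\,e^{\mathcal M+\mathcal T}\sum_{\substack{S\subset R_+\\ S\text{ finite}}}\det\big[K(i,j)\big]_{i,j\in S\cup\{\mathrm l,\mathrm r\}} .
\end{equation}
The last sum is the Fredholm expansion of $\det(\mathbf 1_{R_+}+K)$. Absolute convergence of all these series and integrals is proved in Section~\ref{sec:asym}.

\section{Proof of the main theorems}\label{sec:main}

We first state the four ingredients.

\begin{prop}\label{prop:tau}
For $f,g\in\Omega_L$ and $t\ge0$ there is a function $\tau_t(f,g;q)$, holomorphic in $(\alpha,\beta,q)\in(\mathbb C\setminus\{0\})^3$, such that
\begin{align}
\PP_f(h_t+g\le0)&=\oint\tau_t(f,g;q)\frac{\dif q}{2\pi\ii q}&&\text{if }\alpha,\beta>0;\label{eq:tauprob}\\
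\tau_t(f,g;q)^2&=\pm D_t(f,g;q)&&\text{if the Bethe roots are distinct.}\label{eq:taudet}
\end{align}
\end{prop}

\begin{prop}\label{prop:fred}
In the setting of Section~\ref{sec:objects} with $\eps>0$, and under \eqref{eq:change},
\[
D_t(f,g+t/2;q)=\pm(4\alpha\beta)^{-2}\,\mathsf D_\eps(\zz).
\]
\end{prop}

Let $\mathcal O'\subset\mathcal O$ be the set on which the four roots in $R_0$ for $\eps=0$ are distinct. Its complement is the zero set of their discriminant. This is a holomorphic function, and it is nonzero when $0<\uu<\vv$ and $\zz$ is small.

\begin{prop}\label{prop:conv}
If $\hat f_L\to\ff$, $\hat g_L\to\sg$ and $\eps^3t\to T>0$, then $\mathsf D_\eps\to\mathsf D_0$ pointwise on $\mathcal O'$, and boundedly on its compact subsets.
\end{prop}

\begin{prop}\label{prop:tight}
In the regime \eqref{eq:scaling}, $\sup_{f\in\Omega_L}\E_f|\max h_t+t/2-\max f|=O(\sqrt L)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
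By Proposition~\ref{prop:tau}, $D_t$ is the square of $\tau_t$ or of $\ii\tau_t$. Now take the modulus in \eqref{eq:tauprob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Regard $\tau^L=\tau_t(f_L,g_L+t/2;q)$ as a holomorphic function on $\mathcal O$. By Propositions~\ref{prop:tau}--\ref{prop:conv}, the sequence $(\tau^L)$ is locally bounded on $\mathcal O'$. Each point of $\mathcal O$ is the center of a small complex disc whose boundary lies in $\mathcal O'$, and the same is true of nearby translates of this disc. So $(\tau^L)$ is locally bounded on $\mathcal O$ by the maximum principle.

By Montel's theorem, every subsequence has a further subsequence along which the signs are constant and $\tau^L$ converges locally uniformly to some $\tau^\infty$. On $\mathcal O'$ we have $(\tau^\infty)^2=\pm\mathsf D_0$. Hence $\mathsf D_0$ extends to $\mathcal O$ and has a holomorphic square root, which equals $\tau^\infty$ up to a fourth root of unity. By \eqref{eq:tauprob}, the probabilities converge to $F_T(\ff,\sg)$ along the subsequence. The limit does not depend on the subsequence.
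\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:markov}]
Since Theorem~\ref{thm:limit} holds along all approximating sequences, $F_T$ is continuous on $\mathrm{UC}^2$. By Proposition~\ref{prop:tight}, the laws of $\hat h_t+\eps t/2$ are tight in $\mathrm{UC}$. Let $\mathsf h$ be a subsequential limit.

If $\sg$ is continuous, we can choose $\hat g_L\to\sg$ uniformly. Then Theorem~\ref{thm:limit} shows that $\max(\mathsf h+\sg)$ has the continuous distribution function $r\mapsto F_T(\ff,\sg-r)$. The events $\{\mathsf h+\sg\le0\}$ form a $\pi$-system that generates the Borel sets, so the law of $\mathsf h$ is determined. For general $\sg$, take continuous $\sg_n\downarrow\sg$. Then $\sg_n\to\sg$ in $\mathrm{UC}$ and $\max(\mathsf h+\sg_n)\downarrow\max(\mathsf h+\sg)$, so the formula persists.

We have shown that the transition kernels converge weakly along every convergent sequence of starting points. With the Markov property of TASEP, this gives the joint convergence at several times and the Chapman--Kolmogorov equations for the limit.
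\end{proof}

\section{The free-fermion representation}\label{sec:fermion}

In this section we prove Proposition~\ref{prop:tau}.

\subsection{The intertwining}

Consider spins at sites $0,\dots,L+1$, with the usual operators $\sigma_k^\pm$, $\sigma^z_k$ and $\sigma^x_k=\sigma^+_k+\sigma^-_k$. For $h\in\Omega_L$ define
\[
s_0(h)=(-1)^{h(0)/2},\qquad s_k(h)=h(k)-h(k-1)\ \ (1\le k\le L),\qquad s_{L+1}(h)=(-1)^{n(h)},
\]
where $n(h)=(L-h(L))/2$. A flip at $k$ reverses $s_k$ and $s_{k+1}$. Let $z^2=q$, and write $|h\rangle=z^{n(h)}|s(h)\rangle$ and $\langle h|=z^{-n(h)}\langle s(h)|$. Then $\langle o|h\rangle$ is zero or an integer power of $q$, and its constant term is $\mathbf 1_{o=h}$.

The operators
\[
E_0=\sigma_0^x\sigma_1^+,\qquad E_k=\sigma_k^-\sigma_{k+1}^+\ \ (0<k<L),\qquad E_L=z\sigma_L^-\sigma^x_{L+1}
\]
satisfy $E_k|h\rangle=|h^k\rangle$ if $k$ is a peak of $h$, and $E_k|h\rangle=0$ otherwise. Define the fields $d_0=us_0(h)$, $d_{L+1}=vs_{L+1}(h)$, and $d_k=\frac12s_k(h)$ for $1\le k\le L$. Set
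\[
H_h=\sum_{k=0}^LE_k+\frac12\sum_{k=0}^{L+1}d_k\sigma^z_k-\frac12\Big(\frac L2+u+v\Big).
\]
The constant is chosen so that
\begin{equation}\label{eq:Hh}
H_h|h\rangle=\sum_{k\text{ peak of }h}|h^k\rangle .
\end{equation}
For a peak $k$ of $h$, put $F_{h,k}=\sigma_k^+\sigma_{k+1}^-$ if $0<k<L$, and
\[
F_{h,0}=\big(\alpha\sigma_0^{s_0}+(1-\alpha)\sigma_0^{-s_0}\big)\sigma_1^-,\qquad
F_{h,L}=z^{-1}\sigma_L^+\big(\beta\sigma_{L+1}^{s_{L+1}}+(1-\beta)\sigma_{L+1}^{-s_{L+1}}\big),
\]
where $s=s(h)$. Then $F_{h,k}^2=0$ and
\begin{equation}\label{eq:undo}
F_{h,k}|h^k\rangle=r_k|h\rangle .
\end{equation}
For any $h'\in\Omega_L$, the vector $F_{h,k}|h'\rangle$ is zero or a $z$-independent multiple of $|h'+2\cdot\mathbf 1_{\{k\}}\rangle$.

\begin{lem}\label{lem:conj}
If $k$ is a peak of $h$, then $H_h(1+F_{h,k})=(1+F_{h,k})H_{h^k}$.
\end{lem}

\begin{proof}
Write $F=F_{h,k}$ and $Z=d_k\sigma_k^z+d_{k+1}\sigma^z_{k+1}$, so that $H_h-H_{h^k}=Z$. The claim is
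\[
Z+H_hF-FH_{h^k}=0.
\]
The operator $F$ anticommutes with $Z$ and commutes with the other $\sigma^z_j$. It also commutes with $E_j$ for $j\ne k$, because on a shared site both contain the same factor $\sigma^+$ or $\sigma^-$. So the claim reduces to $[E_k,F]=-Z$.

For $0<k<L$ both sides equal $\frac12(\sigma^z_{k+1}-\sigma^z_k)$. For $k=0$, write $F=X\sigma_1^-$. Then $\sigma_0^xX=\frac12-d_0\sigma_0^z$ and $X\sigma_0^x=\frac12+d_0\sigma_0^z$. Since $d_1=-\frac12$, we get
\[
[E_0,F]=(\tfrac12-d_0\sigma_0^z)\sigma_1^+\sigma_1^--(\tfrac12+d_0\sigma_0^z)\sigma_1^-\sigma_1^+=\tfrac12\sigma_1^z-d_0\sigma_0^z=-Z.
\]
For $k=L$ the same calculation gives $-\frac12\sigma_L^z-d_{L+1}\sigma^z_{L+1}=-Z$.
\end{proof}

If $h'\le h$, then $h'$ can be reached from $h$ by flips. Let $G(h,h')$ be the product of the corresponding factors $1+F$, written from left to right. It does not depend on the sequence of flips. Indeed, flips at adjacent sites must alternate in a prescribed order, and the factors for non-adjacent sites commute and do not affect each other. For arbitrary $o,h$, put $G(o,h)=G(\bar h,o)^{-1}G(\bar h,h)$ for any $\bar h\ge o,h$. Then
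\begin{equation}\label{eq:G}
G(o,h^k)=G(o,h)(1+F_{h,k})\qquad\text{and}\qquad H_oG(o,h)=G(o,h)H_h .
\end{equation}
Take $o=-g$, and define
\begin{equation}\label{eq:taudef}
\Psi_h=\alpha^{\frac{h(0)-o(0)}2}\beta^{\frac{h(L)-o(L)}2}G(o,h)|h\rangle,\qquad \tau_t(f,g;q)=\langle o|e^{tH_o}\Psi_f .
\end{equation}
All our operators act on the vectors $|h\rangle$ with coefficients independent of $z$. So $\tau_t$ depends on $z$ only through $q$, and it is holomorphic as claimed.

\begin{proof}[Proof of \eqref{eq:tauprob}]
A flip at $k$ divides the scalar factor in \eqref{eq:taudef} by $r_k$. Hence \eqref{eq:Hh}, \eqref{eq:undo} and \eqref{eq:G} give
\[
H_o\Psi_h=\sum_{k\text{ peak of }h}r_k(\Psi_{h^k}-\Psi_h).
\]
The right side is the generator of open TASEP applied to $\Psi$. The norm of $\Psi_{h_t}$ grows at most exponentially in the number of flips, which is dominated by a Poisson variable. So Dynkin's formula applies, and $\E_f\Psi_{h_t}=e^{tH_o}\Psi_f$.

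It remains to check that the constant term of $\langle o|\Psi_h$ is $\mathbf 1_{h\le o}$. Since $G(o,h)$ is a product of factors $1\pm F$, the vector $G(o,h)|h\rangle$ is a combination of $|h'\rangle$ with $h'\ge h$. The constant term therefore vanishes unless $h\le o$. If $h\le o$, then $G(o,h)=(1+F_1)\cdots(1+F_N)$, where $N$ is the number of flips from $o$ to $h$. Only the term $F_1\cdots F_N$ takes $|h\rangle$ to $|o\rangle$. By \eqref{eq:undo}, its coefficient is the product of the rates of these flips, which cancels the scalar factor.
\end{proof}

\subsection{Diagonalization}

Let $\psi_k=\sigma_k^-\prod_{j<k}(-\sigma^z_j)$ and $\psi_k^*=\sigma_k^+\prod_{j<k}(-\sigma^z_j)$ be the Jordan--Wigner fermions, and let $W$ be their linear span. With $\gamma=\psi_0-\psi_0^*$, we have
\[
E_0=\psi_1^*\gamma,\quad E_k=\psi_{k+1}^*\psi_k,\quad E_L=z(\psi_{L+1}+\psi^*_{L+1})\psi_L,\quad \sigma^z_k=[\psi_k^*,\psi_k].
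\]
These operators and the $F_{h,k}$ lie in the span $[W,W]$ of commutators, and $1+F=e^F$. Let $\chi_k^h$ be $\psi_k^*$ if $s_k(h)=1$ and $\psi_k$ otherwise, so that $\chi^h_k|h\rangle=0$. Let $\bar\chi_k^h$ be the other one of the two.

We use the classical Onishi formula \cite{OY}. If $U$ is a product of exponentials of elements of $[W,W]$, then
\begin{equation}\label{eq:onishi}
\langle s(o)|U|s(f)\rangle^2=\pm\det\big[\{\bar\chi_i^o,U\chi_j^fU^{-1}\}\big]_{i,j=0}^{L+1}.
\end{equation}
We recall the reason. Suppose first that $s(f)=s(o)$. On a dense subset of the spin group, $U$ factors as $e^{A_1}\exp(\frac12\sum A_{ij}[\chi_i,\bar\chi_j])e^{A_2}$, with $A_1$ quadratic in $\bar\chi$ and $A_2$ quadratic in $\chi$. Both sides then equal $e^{\operatorname{tr}A}$. In general $s(f)$ and $s(o)$ differ at an even number of sites. Multiplying $U$ by the product of $\psi_k+\psi_k^*$ over these sites reduces to the first case.

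\begin{proof}[Proof of \eqref{eq:taudet}]
\emph{Step 1. Eigenvectors.} The map $\Lambda_h=[H_h,\cdot\,]$ preserves $W$ and is skew for $\{\cdot,\cdot\}$. It acts by
\begin{align*}
\Lambda_h\psi_k^*&=d_k\psi_k^*+\psi^*_{k+1}\quad(0\le k<L),&\Lambda_h\psi_k&=-d_k\psi_k-\psi_{k-1}\quad(2\le k\le L),\\
\Lambda_h\psi_L^*&=d_L\psi_L^*+z(\psi_{L+1}+\psi_{L+1}^*),&\Lambda_h\psi_1&=-d_1\psi_1-\gamma,\qquad\Lambda_h\psi_0=-d_0\psi_0-\psi_1^*,\\
\Lambda_h\psi^*_{L+1}&=d_{L+1}\psi^*_{L+1}-z\psi_L,&\Lambda_h\psi_{L+1}&=-d_{L+1}\psi_{L+1}-z\psi_L.
\end{align*}
Let $\Pi_k(\zeta)=\prod_{i=1}^k(\zeta-d_i)$ and $\vartheta=(-w)^{h(0)/2}$. Define a linear functional $\lambda=\lambda^h_\zeta$ on $W$ by the following formulas, in which $1\le k\le L$:
\begin{gather*}
\lambda(\psi_0^*)=(d_0+\zeta)\vartheta,\qquad\lambda(\psi_k^*)=(\zeta^2-u^2)\Pi_{k-1}(\zeta)\vartheta,\qquad\lambda(\psi^*_{L+1})=\frac{z\lambda(\psi_L)}{d_{L+1}-\zeta},\\
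\lambda(\psi_0)=(d_0-\zeta)\vartheta,\qquad\lambda(\psi_k)=-\frac{2\zeta\vartheta}{\Pi_k(-\zeta)},\qquad\lambda(\psi_{L+1})=-\frac{z\lambda(\psi_L)}{d_{L+1}+\zeta}.
\end{gather*}
The relation $\lambda\Lambda_h=\zeta\lambda$ holds identically on every basis vector except $\psi_L^*$. There it is the equation $q\Phi(\zeta)=1$, because $\Pi_L(\zeta)\Pi_L(-\zeta)=(ab)^L$. So the Bethe roots are all the eigenvalues of $\Lambda_h$, and its characteristic polynomial is $(-1)^L\mathcal P$.

Since $\vartheta\Pi_k(\zeta)=\pm m(k,h(k))$ and $\vartheta/\Pi_k(-\zeta)=\pm m(-k,h(k))$, and since $\zeta\mapsto-\zeta$ turns $m(x,y)$ into $m(x,-y)$, we have
\begin{equation}\label{eq:lamXi}
\lambda^f_\zeta(\chi^f_k)=\pm z^{\mathbf 1_{k=L+1}}\frac{\zeta^2-u^2}a\,\Xi_k^f,\qquad
\lambda^o_{-\zeta}(\bar\chi^o_k)=\pm z^{\mathbf 1_{k=L+1}}\frac{\zeta^2-u^2}a\,\Xi_k^g .
\end{equation}

\emph{Step 2. Change of reference.} We claim that
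\begin{equation}\label{eq:cov}
\lambda^o_\zeta\big(G(o,f)\,\phi\,G(o,f)^{-1}\big)=\lambda^f_\zeta(\phi),\qquad\phi\in W.
\end{equation}
It suffices to treat $f=o^k$. By Lemma~\ref{lem:conj}, both sides are left eigenvectors of $\Lambda_f$ for the simple eigenvalue $\zeta$. If $k\ge1$, then $F_{o,k}$ commutes with $\psi_0$, and the two sides agree there. If $k=0$, then $F_{o,0}$ commutes with $\psi_1$, and both sides equal $-2\zeta(-w)^{o(0)/2}/a$ there. These values are nonzero, so \eqref{eq:cov} follows.

\emph{Step 3. The bilinear form.} By skewness there are weights $c(\zeta)$ with
\[
\{\phi,\phi'\}=\sum_{\mathcal P(\zeta)=0}c(\zeta)\lambda^o_{-\zeta}(\phi)\lambda^o_\zeta(\phi').
\]
Use the basis of $W$ in which $\psi_0,\psi_0^*$ are replaced by $\gamma$ and $\psi_0+\psi_0^*$. Then $\{\gamma,\phi\}$ is $-2$ times the $\gamma$-coordinate of $\phi$. Deleting the row and column of $\gamma$ leaves a matrix that is triangular in a suitable order. Cramer's rule gives
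\[
\{\gamma,(\zeta-\Lambda_o)^{-1}\gamma\}=-\frac{2\zeta(ab)^L(\zeta^2-v^2)}{\mathcal P(\zeta)}.
\]
Its residue at a root is $c(\zeta)\lambda_{-\zeta}(\gamma)\lambda_\zeta(\gamma)=-4\zeta^2c(\zeta)$. Hence
\begin{equation}\label{eq:c}
c(\zeta)=-\frac{\Phi}{2\zeta(\zeta^2-u^2)\Phi'} .
\end{equation}
Now apply \eqref{eq:onishi} to $U=e^{\frac t2(\frac L2+u+v)}e^{tH_o}G(o,f)$. By \eqref{eq:cov}, the matrix entries are $\sum_\zeta c(\zeta)e^{t\zeta}\lambda^o_{-\zeta}(\bar\chi_i^o)\lambda^f_\zeta(\chi^f_j)$. Substituting \eqref{eq:lamXi} and \eqref{eq:c}, and collecting the scalar factors from \eqref{eq:taudef}, gives \eqref{eq:D}.
\end{proof}

\section{Reduction to the Fredholm determinant}\label{sec:reduction}

In this section we prove Proposition~\ref{prop:fred}. We use the coordinates $p$, $\zeta$ and $w$ interchangeably. The region $\{\varrho\ge\kappa\}$ is the disc $|w|\le e^{-2\eps\kappa}$, and $R_+=\{w_1,\dots,w_L\}$.

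On this disc $J_u=\sum_{j\ge0}J_u[j]w^j$ is holomorphic and has no zeros. Here $J_u[j]=8k_\uu(2\eps j)$, and in particular $J_u[0]=1/(\alpha(1-\alpha))$. Also $\Phi=J_uJ_v(1+w)^{2L}w^{-L}$. On the boundary circle write $\log(1-q\Phi)=\sum_{k\in\mathbb Z}c_kw^k$. By Lemma~\ref{lem:roots},
\[
1-q\Phi=W_+(w)\prod_{j=1}^L(1-w_j/w),
\]
where $W_+$ is holomorphic and has no zeros on the disc. Taking logarithms, and comparing leading terms at $w=0$, gives
\begin{equation}\label{eq:WH}
\log W_+=\sum_{k\ge0}c_kw^k,\qquad\sum_jw_j^k=-kc_{-k}\ \ (k\ge1),\qquad\prod_jw_j=\pm qJ_u[0]J_v[0]e^{-c_0}.
\end{equation}

\subsection{A walk that crosses the interval}

Consider the weighted directed graph with vertices $(x,y,\pm)$, where $0\le x\le L$ and $y\in x+2\mathbb Z$. Its edges are
\begin{itemize}
\item $(x,y,+)\to(x+1,y\pm1,+)$ and $(x,y,-)\to(x-1,y\pm1,-)$, of weight $1$;
\item $(0,y,-)\to(0,y+2j,+)$, of weight $J_u[j]$, for $j\ge0$;
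\item $(L,y,+)\to(L,y+2j,-)$, of weight $qJ_v[j]$, for $j\ge0$.
\end{itemize}
The weight $\wt$ of a path is the product of its edge weights. A \emph{round} is one trip across the interval and back. The weight of a round, counted with $w^{(\text{height gain})/2}$, sums to $q\Phi$. By \eqref{eq:kbound}, the absolute weight of a round, counted with $e^{-\kappa\eps(\text{height gain})}$, sums to at most $\frac14$. This makes all path sums below absolutely convergent.

Put $\mathfrak m(x,y,+)=m(x,y)$ and $\mathfrak m(x,y,-)=J_um(-x,y)$. For $\zeta\in R_+$, the value of $\mathfrak m$ at each vertex is the weighted sum of its values at the successors. For edges of weight $1$ this is $a+b=1$, and it holds for every $\zeta$. At $x=0$ it is the series for $J_u$. At $x=L$ it is the Bethe equation.

Call a vertex \emph{free} if $y>f(x)$. Jumps go upward, so a path can leave the free region only by a step onto the graph of $f$. There are exactly $L$ vertices at which this can happen, and we call them \emph{exposed}. The values of $\mathfrak m$ at these vertices are $\Xi^f_1,\dots,\Xi^f_L$. For a free vertex $\mathbf x$ and $\zeta\in R_+$, it follows that
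\begin{equation}\label{eq:hit}
\mathfrak m(\mathbf x)=\sum_\pi\wt(\pi)\,\mathfrak m(\text{end of }\pi),
\end{equation}
where $\pi$ runs over paths from $\mathbf x$ stopped on leaving the free region. Indeed, $|\mathfrak m|\le Ce^{-\kappa\eps y}$ on the free region, so paths that survive $n$ rounds contribute $O(4^{-n})$.

Let $\mathfrak L$ be the set of closed paths starting at $(0,0,+)$, and let $n(\pi)\ge1$ be the number of rounds of $\pi$. Write $\max(f\pm\pi)$ for the maximum of $f(x)\pm y$ over the vertices of $\pi$. Undoing the scaling in \eqref{eq:M} gives
\[
\mathcal M=\sum_{\pi\in\mathfrak L}\frac{\wt(\pi)}{2n(\pi)}\big[\max(f-\pi)+\max(g+\pi)\big].
\]

\subsection{The dominant minor}

Let $A_f$ be the $L\times L$ matrix $[\Xi_k^f(w_j)]_{k,j=1}^L$.

\begin{lem}\label{lem:loop}
We have
\begin{equation}\label{eq:loop}
\det A_f\,\det A_g\prod_{R_+}\frac\Phi{a^2J_u\Phi'}=\pm J_u[0]^{\frac{f(0)+g(0)}2}\,(qJ_v[0])^{\frac{f(L)+g(L)}2}\,e^{\mathcal M}.
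\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. The effect of a flip.} Temporarily allow different height functions on the $+$ and $-$ vertices, agreeing at $0$ and $L$. There are still $L$ exposed vertices, and an interior flip can be performed on one sign at a time.

Suppose that $f'$ is obtained by flipping an interior peak $k$ on the $+$ vertices. The exposed vertex $\mathbf x=(k,f(k),+)$ becomes free, and $\mathbf x'=(k+1,f(k)-1,+)$ becomes exposed. The only free predecessor of $\mathbf x'$ is $\mathbf x$. By \eqref{eq:hit} for $f'$, on $R_+$ we have
\[
\mathfrak m(\mathbf x)=\mathcal G\,\mathfrak m(\mathbf x')+(\text{a combination of the rows common to }A_f\text{ and }A_{f'}).
\]
Here $\mathcal G$ is the total weight of paths from $\mathbf x$ to $\mathbf x$ that are free for $f'$, including the trivial path. So $\det A_f=\pm\mathcal G\det A_{f'}$. The same holds for the $-$ vertices.

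For a flip at $0$, take $\mathbf x=(0,f(0),-)$ and $\mathbf x'=(1,f(1),+)$. A free path can reach $\mathbf x'$ only from $(0,f(0),+)$, and it can reach that vertex only from $\mathbf x$. So there is an additional factor $J_u[0]$. For a flip at $L$ the additional factor is $qJ_v[0]$.

Decomposing at returns to $\mathbf x$ shows that $\log\mathcal G$ is the sum over nontrivial free loops at $\mathbf x$ of the weight divided by the number of returns. Move the starting point of each loop to the column $(0,\cdot,+)$. Then $\log\mathcal G$ is the sum of $\wt(\pi)/n(\pi)$ over closed paths that start in this column and are free for $f'$ but not for $f$. Each $\pi\in\mathfrak L$ has $\frac12[\max(f-\pi)-\max(f'-\pi)]$ vertical translates of this kind. Hence the two sides of \eqref{eq:loop} change by the same factor when $f$ is flipped.

Reversing a path, exchanging the signs $\pm$, and negating the heights preserves its weight. So the same conclusion holds when $g$ is flipped. It is therefore enough to prove \eqref{eq:loop} for $f(x)=g(x)=-x$.

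\emph{Step 2. The left side for this profile.} Now $\Xi_k^f=J_u(1+1/w)^{k-1}$, so $A_f$ is a Vandermonde matrix up to column factors:
\[
(\det A_f)^2=\pm\prod_j\Big(J_u(w_j)^2w_j^{1-L}\prod_{i\ne j}(1-w_i/w_j)\Big).
\]
Since $w\partial_w=-ab\,\partial_\zeta$, at $w_j$ we have $ab\,\Phi'/\Phi=W_+(w_j)\prod_{i\ne j}(1-w_i/w_j)$. Together with \eqref{eq:WH}, this shows that the left side of \eqref{eq:loop} is
\[
\pm\prod_j\frac{J_u(w_j)}{w_j^LW_+(w_j)}=\pm(qJ_v[0])^{-L}\exp\Big\{\sum_{k\ge1}kc_kc_{-k}-\sum_{k\ge1}k[\log J_u]_kc_{-k}\Big\}.
\]

\emph{Step 3. The right side for this profile.} The quantity $-x-y$ is maximal just before a jump at $x=0$, and $-x+y$ is maximal just after one. Let $S_0,\dots,S_n$ be half the heights just after these jumps, and let $S_0',\dots,S_n'$ be half the heights just before them, with $S'_0=S'_n$. Then
\[
\tfrac12\big[\max(f-\pi)+\max(g+\pi)\big]=\max_i(S_i-S_0)+\max_i(S_0'-S_i')+(S_0-S_0').
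\]
Both $S$ and $S'$ are bridges with step generating function $q\Phi$. Kac's identity \cite{Kac} says that, under any exchangeable weighting of the steps, $\max_i(S_i-S_0)$ and $\sum_{i=1}^ni^{-1}(S_i-S_0)_+$ have the same weighted sum. So the first two terms contribute to $\mathcal M$ the amount
\[
\sum_{i,i'\ge1}\frac{q^{i+i'}}{i+i'}\Big(\frac1i+\frac1{i'}\Big)\sum_{k\ge1}k[\Phi^i]_k[\Phi^{i'}]_{-k}=\sum_{k\ge1}kc_kc_{-k}.
\]
The third term is half the size of the last jump. It contributes
\[
\sum_{n\ge1}\frac{q^n}n\big[\Phi^n\,w\partial_w\log J_u\big]_0=-\sum_{k\ge1}k[\log J_u]_kc_{-k}.
\]
This agrees with Step 2.
\end{proof}

\subsection{A change of basis}

Let $\mathcal V_f$ be the span of $\Xi^f_1,\dots,\Xi^f_L$, regarded as functions on $R$. Summing geometric series gives the identities of rational functions
\begin{equation}\label{eq:bdry}
\begin{aligned}
\ee_\uu(\ff(0))\,\Xi_0^f&=\frac{Y_{\mathrm l}}{2\eps\alpha},&Y_{\mathrm l}&:=\mathcal L[\ee_\uu\mathbf 1_{y>\ff(0)}];\\
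\ee_\vv(\ff(1))\,\Xi^f_{L+1}&=\frac{2^{L+2}}\eps\cdot\frac{Y_{\mathrm r}}{2\eps\beta},&Y_{\mathrm r}&:=j_\uu\mu\,\mathcal L[\ee_\vv\mathbf 1_{y>\ff(1)}].
\end{aligned}
\end{equation}

\begin{lem}\label{lem:basis}
Extend $X^\ff_{\mathrm l}$ and $X^\ff_{\mathrm r}$ by zero to $R_+$. For $\xi\in R_+$, extend $X^\ff_\xi$ to $R_+$ by $(1-\eps^2\xi^2)\ell(\xi)\mathbf 1_{\{\xi\}}$. Then $X^\ff_\xi$, $X^\ff_{\mathrm l}+Y_{\mathrm l}$ and $X^\ff_{\mathrm r}+Y_{\mathrm r}$ belong to $\mathcal V_f$.
\end{lem}

\begin{proof}
Say that a pair $\phi$ is \emph{free} if $\phi_+$ is supported on $y>\ff(0)$ and $\phi_-$ is supported on $y>\ff(1)$. In that case $\mathcal X\phi$ is a finite sum over walks that cross the interval once and touch $f$, each weighted by $\mathfrak m$ at its endpoint. Summing over the steps after the first touch, using $a+b=1$, shows that $\mathcal X\phi\in\mathcal V_f$.

Suppose also that $\phi=\nu+\mathbf J\mathbf P\phi$. Since $\mathcal L[(P^\pm+Q^\pm)\phi_\pm]=\mu\mathcal L\phi_\pm$ and $\mathcal Lk_\uu=j_\uu$, for large $\varrho(p)$ we get
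\begin{equation}\label{eq:flux}
\mathcal X\phi=\mathcal L\nu_++j_\uu\mu\,\mathcal L\nu_-+(\zz\varphi-1)\mu^{-1}\mathcal L[P^+\phi_+].
\end{equation}
We will use that $\phi_i-\nu_i$ and $\tilde\nu_i$ are $O(e^{\kappa y})$, which is shown in the proof of Lemma~\ref{lem:X}.

For $\xi\in R_+$, the Bethe equation gives $\nu_\xi=\mathbf J(\mathbf P+\mathbf Q)\nu_\xi$. Hence $\phi_\xi=\mathbf J\mathbf P\phi_\xi$, and in particular $\phi_\xi$ is free. Moreover $P^+\phi_{\xi,+}=\mu(\xi)\ee_\xi+O(e^{\kappa y})$. So its transform continues meromorphically to $0<|w|<e^{-2\eps\kappa}$. Its only pole there is at $p=\xi$, with residue $\mu(\xi)(1-\eps^2\xi^2)$. By \eqref{eq:flux} with $\nu=0$, the function $\mathcal X\phi_\xi$ takes the stated values on $R_+$.

For $i\in\{\mathrm l,\mathrm r\}$, write $\nu_i=\nu+\nu'$, where $\nu$ is the restriction to the free region. Then $\mathbf P\nu'=0$, so $\phi=\phi_i-\nu'$ is free and satisfies $\phi=\nu+\mathbf J\mathbf P\phi$. Since $\mathbf P\phi=O(e^{\kappa y})$, \eqref{eq:flux} gives $\mathcal X\phi=Y_i$ on $R_+$. On the other hand, $\mathcal X\nu'=-Y_i$ as rational functions, because the two halves of a bilateral geometric series have opposite continuations. So $\mathcal X\phi=X_i^\ff+Y_i$ on all of $R$.
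\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fred}]
Replacing $g$ by $g+t/2$ multiplies each $\Xi^g_i$ by $w^{t/4}$. So the matrix in \eqref{eq:D} is $[\sum_R\varpi\,\Xi^g_i\Xi^f_j]$, where
\[
\varpi=\frac{\mathcal E\,\Phi}{a^2J_u\Phi'}=\frac{\eps^2}2\cdot\frac{\mathcal E(p)}{(1-\eps p)^2j_\uu(p)\ell(p)} .
\]
By Lemma~\ref{lem:basis}, the functions $X^\ff_\xi/X^\ff_\xi(\xi)$ form a basis of $\mathcal V_f$ that restricts to the standard basis on $R_+$. Pass to these bases for $f$ and $g$. This extracts the factor $\det A_f\det A_g$. Next use \eqref{eq:bdry}, and replace $Y_{\mathrm l},Y_{\mathrm r}$ by $-X_{\mathrm l},-X_{\mathrm r}$ by row and column operations.

The roots in $R_+$ now contribute only the diagonal entries $\varpi(\xi)$. Divide row $\xi$ by $\varpi(\xi)$. Divide rows $\mathrm l$ and $\mathrm r$ by $\eps^2\mathcal E(\uu)/2$ and $\eps^2\mathcal E(\vv)/2$. Up to a diagonal conjugation, the resulting matrix is $\mathbf 1_{R_+}+K$.

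It remains to collect the factors. We have
\[
(\alpha^2J_u[0])^{f(0)/2}=\ee_\uu(\ff(0))\qquad\text{and}\qquad(\beta^2J_v[0])^{f(L)/2}=\ee_\vv(\ff(1)).
\]
So the factors in \eqref{eq:D}, \eqref{eq:loop} and \eqref{eq:bdry} that involve the endpoint values of $f$ cancel, and likewise for $g$. The factors not involving $t$ multiply to
\[
q\cdot\frac{\eps^2/2}{(2\eps\alpha)^2}\cdot\frac{4^{L+2}}{\eps^2}\cdot\frac{\eps^2/2}{(2\eps\beta)^2}\,e^{\mathcal M}=\frac{\zz\,e^{\mathcal M}}{4(4\alpha\beta)^2}.
\]
By \eqref{eq:WH}, the factors involving $t$ multiply to
\[
e^{-t(\frac L2+u+v)}\Big(\frac{\alpha^2\beta^2}q\Big)^{t/4}\mathcal E(\uu)\mathcal E(\vv)\prod_{R_+}\mathcal E=\pm\exp\Big\{t\sum_{R_+}\big(\zeta-\tfrac12\big)-\frac{tc_0}4\Big\}.
\]
Finally, $\sum_{R_+}(\zeta-\frac12)=\sum_{k\ge1}(-1)^{k-1}kc_{-k}=[ab\log(1-q\Phi)]_0$. So the exponent is $-t[\zeta^2\log(1-q\Phi)]_0$. The substitution $w=e^{-2\eps(\kappa+\ii s)}$ identifies this with $\mathcal T$.
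\end{proof}

\section{Asymptotic estimates}\label{sec:asym}

In this section the parameters lie in a compact subset of $\mathcal O'$, and $\eps\ge0$ is small. Constants may depend on this set, on $T$, and on a bound for $|\max\ff|+|\max\sg|$, but not on $\eps$. For fixed $\eps>0$, the bounds on path sums below hold throughout $\mathcal O$. With $\omega^*=\max_s|\omega(s)|$, the reflection principle gives
\begin{equation}\label{eq:gauss}
\E e^{\lambda\omega^*}\le4e^{\lambda^2/2},\qquad\lambda\ge0 .
\end{equation}

\begin{lem}\label{lem:cubic}
For $r\ge1$, at most $Cr^2$ roots have modulus at most $r$. For $\xi\in R_+$,
\[
|\mu(\xi)|\asymp|\xi|,\qquad|1\pm\eps\xi|\asymp1,\qquad\varrho(\xi)\le C|\xi|,\qquad|\mathcal E(-\xi)|=|\mathcal E(\xi)|^{-1}\le Ce^{-c|\xi|^3}.
\]
\end{lem}

\begin{proof}
The entire function defining $R$ is bounded by $Ce^{2|p|^2}$ and converges locally uniformly as $\eps\to0$. So Jensen's formula gives the count, and the roots converge by Hurwitz's theorem. It suffices to prove the other bounds for $\eps>0$.

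The Bethe equation gives $|\mu(\xi)|\asymp|\xi|$. Write $x=\eps\xi$ and $1-x^2=e^{-s}$, with $s=\eta+\ii\theta$ and $|\theta|\le\pi$. Then $0\le\eta\le C\eps^2\log|\xi|$. It follows that $|x|\le\sqrt2$ and $\eta\le1$. Hence $|1\pm x|\asymp1$, $\varrho(\xi)\le C|\xi|$, and $|s|\asymp|x|^2$.

We have $|\mathcal E(\xi)|^{-1}=e^{\frac t2\operatorname{Re}\Theta(s)}$, where $\Theta=\operatorname{artanh}x-x$ and $x=\sqrt{1-e^{-s}}$. Differentiating gives $\Theta'(s)=x/2$. For $s=\ii\theta$ with $0\le\theta\le\pi$,
\[
x=\sqrt{2\sin(\theta/2)}\;e^{\ii(\pi-\theta)/4}.
\]
Integrating, and using conjugation symmetry for $\theta<0$, we get $\operatorname{Re}\Theta(\ii\theta)\le-c|\theta|^{3/2}$. Also $|\Theta(s)-\Theta(\ii\theta)|\le\eta|s|^{1/2}$. So $\operatorname{Re}\Theta(s)\le-c|s|^{3/2}+C\eta|s|^{1/2}$. Since $t\asymp\eps^{-3}$, this yields
\[
\tfrac t2\operatorname{Re}\Theta(s)\le-c|\xi|^3+C|\xi|\log|\xi|.\qedhere
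\]
\end{proof}

\begin{lem}\label{lem:X}
For every index $i$ and every $p\in R_0\cup R_-$, we have $|X^\ff_i(p)|\le e^{C(1+|\xi_i|^2+|p|^2)}$.
\end{lem}

\begin{proof}
Let $\|\phi\|=\sup_ye^{-\kappa y}|\phi(y)|$. In this norm $P^\pm$ is bounded by $e^{\kappa^2/2}$, and convolution with $k_\uu$ or $k_\vv$ is bounded by $1$. Hence $\|(\mathbf J\mathbf P)^2\|\le|\zz|e^{\kappa^2}\le\frac14$.

Note that $|M^\pm|\le C+\omega^*$. Bounding $\mathbf 1_{y>M^+}$ by $e^{(\kappa-\varrho(\uu))(y-M^+)}$ and using \eqref{eq:gauss} gives $\|\tilde\nu_{\mathrm l}\|\le C$. The same holds for $\tilde\nu_{\mathrm r}$. For $\xi\in R_+$, bounding $\mathbf 1_{y\le M^\pm}$ by $e^{(\varrho(\xi)-\kappa)(M^\pm-y)}$ gives $\|\tilde\nu_\xi\|\le e^{C|\xi|^2}$. So the series in \eqref{eq:phi} converges geometrically, and $\|\phi_i-\nu_i\|\le e^{C(1+|\xi_i|^2)}$.

Since $\varrho(p)\le3\kappa/4$,
\[
|\mathcal L[Q^\pm\phi](p)|\le\|\phi\|\,\E\int_{y\le M^\pm}e^{\kappa\omega^*}e^{(\kappa-\varrho(p))y}\,\dif y\le\|\phi\|\,e^{C(1+|p|^2)}.
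\]
This controls $\mathcal X(\phi_i-\nu_i)$. The term $\mathcal X\nu_i$ is given by \eqref{eq:cont}, which also holds for $\xi\in R_+$. It is bounded by \eqref{eq:gauss}, because $|\xi_i-p|\ge c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conv}]
By Donsker's theorem and the Skorokhod representation, we may couple each walk so that it converges uniformly to a Brownian motion. By the definition of the topology on $\mathrm{UC}$, the maxima $M^\pm$ and the maxima in \eqref{eq:M} then converge almost surely.

\emph{Step 1. The kernel.} Consider one term of the series for $\mathcal X(\phi_i-\nu_i)(p)$, following fixed roots as $\eps\to0$. Given the walks, it is a Riemann sum in the final height $y$ and finitely many jumps $y_l\ge0$. The summand converges locally uniformly away from finitely many hyperplanes. By \eqref{eq:kbound} and the proof of Lemma~\ref{lem:X}, it is bounded by
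\[
C\exp\Big\{C\sum_l\omega_l^*-\frac\kappa4\Big(|y|+\sum_ly_l\Big)\Big\}.
\]
So the sum converges almost surely, and by \eqref{eq:gauss} its expectation converges. Formula \eqref{eq:cont} converges too. The series is dominated geometrically, so $X_i^\ff(p)$ and $X^\sg_i(p)$ converge. By Lemmas~\ref{lem:roots}, \ref{lem:cubic} and~\ref{lem:X}, each entry $K(i,j)$ converges, and
\[
|K(i,j)|\le e^{-c|\xi_i|^3+C(1+|\xi_i|^2+|\xi_j|^2)}.
\]

\emph{Step 2. The Fredholm expansion.} By Hadamard's inequality, a term of \eqref{eq:Dfred} with $|S|=n$ is at most
\[
C^{n+1}(n+2)^{(n+2)/2}\prod_{\xi\in S}e^{-c|\xi|^3}.
\]
By the count in Lemma~\ref{lem:cubic}, these bounds have uniformly small tails, both in $n$ and in $\max_{\xi\in S}|\xi|$. So the expansion converges absolutely, and it converges as $\eps\to0$.

\emph{Step 3. The loop functional.} In \eqref{eq:M} all jumps are nonnegative and $\sum_ly_l=-\sum_l\omega_l(1)$. So the bracket is at most $C+4\sum_l\omega_l^*$ in modulus. By \eqref{eq:kbound}, the product of kernels is at most
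\[
e^{-\kappa\sum_l\omega_l(1)}\prod_l2e^{-\kappa y_l/4}.
\]
Hence the $n$th term is $O(4^{-n})$. Each term converges by the argument of Step 1.

\emph{Step 4. The time term.} On the contour defining $\mathcal T$, the function $p^2j_\uu j_\vv$ is bounded, and
\[
|\mu(p)|=|\cosh(\eps(\kappa+\ii s))|^L\le Ce^{-cs^2}.
\]
Dominated convergence completes the proof.
\end{proof}

\appendix
\section{Tightness of the height}\label{sec:tight}

Here we prove Proposition~\ref{prop:tight}. Couple all height functions by using the same Poisson clocks, thinning the boundary clocks when the rates differ. This coupling preserves the order of heights, provided the lower function has the larger rates. Let $\operatorname{osc}$ denote the oscillation on $\{0,\dots,L\}$. We use three known facts.
\begin{enumerate}
\item[(i)] For stationary TASEP on $\mathbb Z$ with density $\frac12$, the increment $h_t(0)-h_0(0)$ has mean $-t/2$ and variance $O(t^{2/3})$ \cite{BS}.
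\item[(ii)] The stationary current of open TASEP is $\mathcal J=Z_{L-1}/Z_L$, where \cite{DEHP}
\[
Z_L=\sum_{k=1}^LB_{L,k}\sum_{i=0}^k\alpha^{-i}\beta^{i-k},\qquad B_{L,k}=\frac{k\,(2L-1-k)!}{L!\,(L-k)!}.
\]
In particular $\mathcal J=\frac{L+2}{4L+2}$ when $\alpha=\beta=1$.
\item[(iii)] The stationary particle configuration lies stochastically between the product measures of densities $\alpha$ and $1-\beta$. This follows from attractiveness, since a product measure is stationary when the boundary rates sum to $1$.
\end{enumerate}

Let $h^\flat$ start from the flat profile $\flat(k)=-(k\bmod2)$, and put $V=\max h^\flat_t+t/2$.

First take $\alpha=\beta=1$. A boundary flip is allowed on the segment whenever it is allowed on $\mathbb Z$. So the process on $\mathbb Z$ stays above $h^\flat$ if it starts above it, and (i) gives $\E V_+=O(\sqrt L)$. Restarting from a flat profile above the current one gives $\E\max h^\flat_{nt}\le n(\E\max h^\flat_t+2)$. Letting $n\to\infty$, we find $\E\max h^\flat_t\ge-2\mathcal Jt-2$. By (ii), $\E V\ge-O(\sqrt L)$. Therefore
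\begin{equation}\label{eq:neg}
\E V_-=O(\sqrt L).
\end{equation}
Lowering the boundary rates raises $V$, so \eqref{eq:neg} also holds in the regime \eqref{eq:scaling}. We work in that regime from now on.

We have
\[
\frac{B_{L-1,k}}{B_{L,k}}\ge\frac{L(L-k)}{(2L-k)^2}\ge\frac14-\frac{k^2}{4L^2}.
\]
By Stirling's formula, the $k$th term of $Z_L$ is at most $C4^LL^{-3/2}k^2e^{-ck^2/L}$, and it is at least a constant multiple of this for $k\le\sqrt L$. So $k^2$ has average $O(L)$ with respect to these terms, and $\mathcal J\ge\frac14-O(1/L)$.

Let $\tilde h$ be the stationary process with $\tilde h_0(0)=0$. Then $\E\tilde h_t(0)+t/2\le O(\sqrt L)$. By (iii), $\E\operatorname{osc}\tilde h_s=O(\sqrt L)$ for every $s$. Monotonicity gives $|h_t^\flat-\tilde h_t|\le\operatorname{osc}\tilde h_0+2$. Hence $\E V\le O(\sqrt L)$ and $\E\operatorname{osc}h^\flat_t=O(\sqrt L)$. Combining these bounds with \eqref{eq:neg}, we obtain
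\[
\E\max_k|h_t^\flat(k)+t/2|=O(\sqrt L).
\]

Finally, the formula of Theorem~\ref{thm:finite} is symmetric in $f$ and $g$. So $\max(h_t+\flat)$ under $\PP_f$ has the same law as $\max(h^\flat_t+f)$. The proposition follows.\qed

\begin{thebibliography}{99}
\bibitem{ACS} A. Aggarwal, I. Corwin and D. Schmid. Periodic directed landscape. arXiv:2607.18104.
\bibitem{BLL} J. Baik, Y. Liao and Z. Liu. Periodic KPZ fixed point with general initial conditions. arXiv:2603.01964.
\bibitem{BL} J. Baik and Z. Liu. Fluctuations of TASEP on a ring in relaxation time scale. \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).
\bibitem{BCY} G. Barraquand, I. Corwin and Z. Yang. Stationary measures for integrable polymers on a strip. \emph{Invent. Math.} 237 (2024).
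\bibitem{BLD} G. Barraquand and P. Le Doussal. Steady state of the KPZ equation on an interval and Liouville quantum mechanics. \emph{EPL} 137 (2022).
\bibitem{BKWW} W. Bryc, A. Kuznetsov, Y. Wang and J. Weso\l owski. Markov processes related to the stationary measure for the open KPZ equation. \emph{Probab. Theory Related Fields} 185 (2023).
\bibitem{BWW} W. Bryc, Y. Wang and J. Weso\l owski. From the asymmetric simple exclusion processes to the stationary measures of the KPZ fixed point on an interval. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).
\bibitem{BZ} W. Bryc and P. Zatitskii. A two-line representation of stationary measure for open TASEP. \emph{Electron. J. Probab.} 29 (2024).
\bibitem{CK} I. Corwin and A. Knizel. Stationary measure for the open KPZ equation. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{CN} N. Cramp\'e and R. Nepomechie. Equivalent T-Q relations and exact results for the open TASEP. \emph{J. Stat. Mech.} (2018).
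\bibitem{DZ} D. Dauvergne and L. Zhang. The directed landscape in half-space. arXiv:2604.10020.
\bibitem{DEHP} B. Derrida, M. Evans, V. Hakim and V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26 (1993).
\bibitem{DGR} A. Dunlap, Y. Gu and T. Rosati. Invariant measures for the open KPZ equation: an analytic perspective. arXiv preprint, December 2025.
\bibitem{GE} J. de Gier and F. Essler. Bethe ansatz solution of the asymmetric exclusion process with open boundaries. \emph{Phys. Rev. Lett.} 95 (2005).
\bibitem{GMRW} J. de Gier, W. Mead, D. Remenik and M. Wheeler. Pfaffian transition probability and correlation kernel of TASEP in half-space. Preprint.
\bibitem{GP} U. Godreau and S. Prolhac. Spectral gaps of open TASEP in the maximal current phase. \emph{J. Phys. A} 53 (2020).
\bibitem{Kac} M. Kac. Toeplitz matrices, translation kernels and a related problem in probability theory. \emph{Duke Math. J.} 21 (1954).
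\bibitem{LM} A. Lazarescu and K. Mallick. An exact formula for the statistics of the current in the TASEP with open boundaries. \emph{J. Phys. A} 44 (2011).
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{MS} K. Motegi and K. Sakai. Vertex models, TASEP and Grothendieck polynomials. \emph{J. Phys. A} 46 (2013).
\bibitem{NY} M. Noumi and Y. Yamada. Birational Weyl group action arising from a nilpotent Poisson algebra. In \emph{Physics and Combinatorics 1999}, World Scientific, 2001.
\bibitem{OY} N. Onishi and S. Yoshida. Generator coordinate method applied to nuclei in the transition region. \emph{Nuclear Phys.} 80 (1966).
\bibitem{Pro} S. Prolhac. Finite-time fluctuations for the totally asymmetric exclusion process. \emph{Phys. Rev. Lett.} 116 (2016).
\bibitem{SY} D. Schmid and Z. Yang. Stationary measures of the open KPZ equation: a short proof. arXiv:2610.37618.
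\bibitem{Sch} G. Sch\"utz. Exact solution of the master equation for the asymmetric exclusion process. \emph{J. Stat. Phys.} 88 (1997).
\bibitem{Zha} X. Zhang. TASEP in half-space. arXiv preprint, 2024.
\end{thebibliography}

\end{document}
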